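# Artin Billiards with Arbitrary Angles: Resonance Expansion of Correlation Functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The decay of correlations in the Artin billiard is known from group theory, which applies because the modular triangle tiles the Lobachevsky plane. A general polygon does not tile, and its billiard flow is discontinuous. We treat all hyperbolic polygons of finite area, with or without ideal vertices, and more generally hyperbolic surfaces with arbitrary cone angles and cusps. For every $\sigma<1/2$ we prove that a correlation function equals its equilibrium value, plus finitely many damped modes, plus $O(e^{-\sigma t})$. The observables may be Hölder with exponent $1/2$, or may have jumps. For a Hölder exponent $\nu<1/2$ the expansion holds for all $\sigma<\nu$. These thresholds are sharp on every table. The proof uses Artin's base point coordinates, Sobolev norms of mixed smoothness and Hardy's inequality.

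## 1. *Artin Dynamical System with Arbitrary Angles*

We begin with the system of Artin [1] and the family to which it belongs. Artin studied free motion on the modular surface, the double of the triangle with angles $\pi/2,\pi/3,0$. Poghosyan, Babujian and Savvidy [2] bounded its correlation functions by $M(\epsilon)e^{-n|t|/2}$ for observables built from modular forms of weight $n$, after removing a small part of the phase space. For general smooth observables the exponent is $1/2$ [3, 4].

These results depend on the tiling. If a nonzero angle is not of the form $\pi/m$, trajectories passing on the two sides of the vertex separate, and representation theory no longer applies. We shall show that every exponent below $1/2$ survives, apart from finitely many modes. The precise statement is the theorem in Section 5.

A *cell* is a compact geodesic triangle. To form a *cusp*, take a discrete subset of a horizontal line in the upper half-plane, invariant under $x\mapsto x+1$, and divide its closed convex hull $\mathcal C$ by this translation. The sides of a cusp are its *windows*. Throughout, $\bar{\mathcal F}$ is a connected oriented surface of curvature $-1$, obtained by gluing the sides of finitely many cells and cusps isometrically in pairs, with each window glued to a cell. The total angles at the vertices are arbitrary.

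The double of any polygon of finite area has this form: cut off each ideal vertex along a chord of a small horocycle and triangulate the rest. The billiard flow is a factor of the geodesic flow on the double.

A trajectory crosses a bounded number of sides per unit time. Indeed, while near a vertex it subtends an angle less than $\pi$ there, and away from the vertices successive crossings are a definite distance apart. The geodesic flow $\phi_t$ is therefore defined almost everywhere on the space $\mathcal M$ of unit vectors. It preserves the normalised Liouville measure $\mu$. We study

$$\mathcal D_t(f,g)=\int_{\mathcal M} f\,(g\circ\phi_t)\,d\mu .$$

Let $0<\nu\le 1/2$. An observable is *of class $\nu$* if:

- over each cell, and over each compact part of a cusp, it belongs to the Sobolev space $H^s$ for all $s<\nu$;
- above some height in each cusp it is bounded and uniformly $\nu$-Hölder.

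Bounded $\nu$-Hölder functions are of class $\nu$. Cusp forms, and indicators of compact domains with piecewise smooth boundary, give observables of class $1/2$.

**Coordinates.** Place each cell in its own copy of the unit disc. As in [1], we describe a line by its base points: $\ell=(\xi,\eta)$ runs from $e^{i\eta}$ to $e^{i\xi}$, and $\ell^*=(\eta,\xi)$ is its reverse. Let $\mathcal E$ be the disjoint union of these spaces of lines, one for each cell. Put

$$P(x,\eta)=\frac{1-|x|^2}{|x-e^{i\eta}|^2},\qquad \Phi(\xi,\eta)=\log\sin^2\frac{\xi-\eta}{2}.$$

A unit vector at $x$ has coordinates $(\xi,\eta,r)$, where $r=-\log P(x,\eta)$. The flow is $r\mapsto r+t$, and $d\mu=c_\mu e^{-\Phi}d\xi\,d\eta\,dr$. An isometry $\gamma$ and the reversal of velocity act by

$$(\xi,\eta,r)\mapsto(\gamma\xi,\gamma\eta,r+\log\gamma'(\eta)),\qquad (\xi,\eta,r)\mapsto(\eta,\xi,\Phi-r),\tag{1.1}$$

and

$$e^{\Phi(\gamma\xi,\gamma\eta)}=\gamma'(\xi)\gamma'(\eta)e^{\Phi(\xi,\eta)}.\tag{1.2}$$

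The lines through a point $v$ form the graph $\eta=\iota_v(\xi)$ of the half-turn about $v$, and $\iota_v'>0$.

**Ergodicity.** We use a version of the argument of Hopf and Sinai (see [18]). The flux through a circle is proportional to its length. Hence the vectors which come within distance $\rho$ of a vertex in a given time interval of bounded length have measure $O(\rho)$.

Let $\psi$ be the time average of a continuous function with compact support away from the vertices. The past and future averages agree almost everywhere. We regard $\psi$ as a function on the connected open set of lines meeting the interior of a given cell, and count time from the midpoint of the chord. Let $V$ be a relatively compact open set of such lines. Let $\Sigma_T^\pm$ be the closed set of lines whose trajectory hits a vertex within time $T$ in the future ($+$) or past ($-$), and put $\Sigma^\pm=\bigcup_T\Sigma_T^\pm$.

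At time $-t$ the lines $(\xi,\eta)$ and $(\xi+h,\eta)$ are at distance at most $C|h|e^{-t}$. They have the same past average unless the first trajectory comes that close to a vertex at some time $-t$. The lines of $V$ for which this happens with $t\ge T$ have measure at most $C_V|h|e^{-T}$.

Taking $T=0$ shows that $\partial_\xi\psi$ is a locally finite measure. For general $T$ it shows that the total variation of this measure on $V\setminus\Sigma_T^-$ is $O(e^{-T})$. Thus $\partial_\xi\psi$ is carried by $\Sigma^-$. Likewise $\partial_\eta\psi$ is a measure carried by $\Sigma^+$, so $\psi$ has locally bounded variation.

On a $C^1$ curve, the gradient of such a function is its jump times the unit normal times arc length [19, Theorem 3.77]. The sets $\Sigma^\pm$ lie on countably many graphs $\eta=\iota_v(\xi)$, whose normals have both components nonzero. Therefore both derivatives are carried by $\Sigma^+\cap\Sigma^-$ and have no atoms. This set consists of lines through two unfolded vertices, so it is countable.

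It follows that $\psi$ is constant over each cell. Cells joined by a side or by a cusp share an open set of trajectories, so the constants agree. Hence *the flow is ergodic*.

## 2. *Construction and Counting of Geodesic Trajectories*

After leaving a cell, a trajectory enters the next cell either at once or after crossing a cusp. A *branch* is specified by the side of exit and, if this is a window, by the side through which the unfolded trajectory leaves $\mathcal C$. It comes with the isometry $\gamma$ that returns the next unfolded cell to its standard position.

Since cells and $\mathcal C$ are convex, the domain $D$ of a branch is exactly the set of lines that cross these one or two sides in the prescribed direction. This means that certain endpoints, the *left marks*, lie strictly to the left of the line, and the others, the *right marks*, lie strictly to the right.

A *word* $w$ of $n$ consecutive branches has an isometry $\gamma_w$ and a domain $D_w$, described by all its unfolded marks. We consider only words with $D_w\neq\emptyset$. Take $\xi<\eta<\xi+2\pi$. Each mark $v$ puts $\eta$ on one side of $\iota_v(\xi)$, and maxima and minima of increasing functions are increasing. Thus

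$$D_w=\{\iota^-(\xi)<\eta<\iota^+(\xi)\},\qquad \iota^\pm\ \text{increasing}.\tag{2.1}$$

The image $\gamma_wD_w$ has the same form, and $(\gamma_wD_w)^*$ is the domain of the reversed word.

**Expansion.** Put $a=\gamma_w^{-1}0$ and $\lambda_w=e^{\operatorname{dist}(0,a)}$. The flight time along $w$ is $\log\lambda_w+O(1)$, so

$$\lambda_w\ge c\,e^{cn}.\tag{2.2}$$

We have $\gamma_w'=P(a,\cdot)$. The functions $\log P(\cdot,\xi)$ and $-\log P(\cdot,\eta)$ are $1$-Lipschitz and grow at unit speed along $\ell$. For $(\xi,\eta)\in D_w$ this gives $|e^{i\xi}-a|\asymp\lambda_w^{-1}$ and $|e^{i\eta}-a|\asymp1$. Hence, for a constant $c_0>0$ and all $j\ge 1$,

$$\begin{aligned}
&\gamma_w'\asymp\lambda_w,&&|\gamma_w^{(j)}|\le C_j\lambda_w^{j}&&\text{within } c_0/\lambda_w \text{ of }\xi,\\
&\gamma_w'\asymp\lambda_w^{-1},&&|\gamma_w^{(j)}|\le C_j\lambda_w^{-1}&&\text{within } c_0 \text{ of }\eta .
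\end{aligned}\tag{2.3}$$

**Counting.** We need an analogue of Bunimovich's linear complexity bound (see [18]). Fix $\ell_0\in\mathcal E$ and call $w$ *present* if $\ell_0\in\overline{D_w}$.

Two different present extensions of a word by one branch share a mark that is left for one and right for the other. If they leave the cell through different sides, take the common vertex of those sides. Otherwise they cross the same cusp. The closed horocyclic arcs beneath their two exit windows then both contain the last point of $\ell_0$ on the horocycle. So the windows are adjacent, and we take their common endpoint. In both cases the shared mark must lie on $\ell_0$.

Call a step *positive* if it has no right mark on $\ell_0$, and *negative* if it has no left mark on $\ell_0$. We have shown that a word has at most six present extensions, of which at most one is positive and at most one is negative.

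Let $w$ be present. By passing to a limit of lines in $D_w$, we see that $\ell_0$ meets the closed unfolded cells at times $t_0\le\dots\le t_n$ with $t_{i+k}-t_i\ge ck-C$. The marks of step $i$ that lie on $\ell_0$ belong to $[t_{i-1}-C,t_i+C]$.

A line of $D_w$ distinct from $\ell_0$ crosses $\ell_0$ at most once. The crossing lies in at most $C_1$ of these intervals, and they are consecutive. The marks on $\ell_0$ before the crossing are all of one kind, and those after it are of the other. So $w$ consists of a run of steps of one sign, at most $C_1$ arbitrary steps, and a run of the other sign. Therefore

$$\#\{w:\ |w|=n,\ \ell_0\in\overline{D_w}\}\le 2(n+1)6^{C_1}.\tag{2.4}$$

By reversal the same bound holds for the sets $\gamma_wD_w$.

## 3. *Geodesic Flow and Physical Observables on $\bar{\mathcal F}$*

Fix $0<\sigma<s<\nu\le1/2$. Let $z$ be complex with $-\sigma\le\operatorname{Re}z\le1$, and put $b=\operatorname{Im}z$. A *dyadic length* is a number $2\pi2^{-j}$.

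Choose a compact set $\mathcal E_0=\mathcal E_0^*\subset\mathcal E$ that contains all lines meeting the cells and is a union of grid squares of dyadic side $\beta_0$. By subdividing, we take $\beta_0<1$ small compared with $c_0$ and with the distance from $\mathcal E_0$ to the diagonal. For functions on $\mathcal E_0$ define

$$\langle F,G\rangle=\iint F(\xi,\eta)\,G(\eta,\xi)\,e^{-(1+z)\Phi}\,d\xi\,d\eta,$$

$$(L_\gamma F)(\gamma\xi,\gamma\eta)=\gamma'(\eta)^zF(\xi,\eta),\qquad \mathcal L_z=\sum_{\text{branches}}L_\gamma 1_D .$$

Then $\mathcal L_z^n=\sum_{|w|=n}L_{\gamma_w}1_{D_w}$, and (1.2) gives

$$\langle L_\gamma F,G\rangle=\iint F(\xi,\eta)\,G(\gamma\eta,\gamma\xi)\,\gamma'(\xi)^{-z}e^{-(1+z)\Phi}\,d\xi\,d\eta.\tag{3.1}$$

**Sobolev norms.** Write $\langle p\rangle=(1+p^2)^{1/2}$ and

$$\|v\|_{H^{\pm s}_\alpha}^2=\int\langle\alpha p\rangle^{\pm2s}|\hat v(p)|^2dp,\qquad [v]_I^2=\iint_{I\times I}\frac{|v(x)-v(y)|^2}{|x-y|^{1+2s}}\,dx\,dy .$$

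We use classical facts valid for $s<1/2$ [17]. If $I=\mathbb R$ or $|I|=\alpha$, then

$$\|1_Iv\|_{H^s_\alpha}^2\asymp\int_I|v|^2+\alpha^{2s}[v]_I^2.\tag{3.2}$$

Hardy's inequality states that

$$\int|x-x_0|^{-2s}|v(x)|^2dx\lesssim[v]_{\mathbb R}^2.\tag{3.3}$$

In two variables we use the tensor product norm

$$\|u\|_{\alpha,\beta}^2=\iint\langle\alpha p\rangle^{2s}\langle\beta q\rangle^{-2s}|\hat u(p,q)|^2dp\,dq.$$

It inherits the following properties from $H^{\pm s}(\mathbb R)$. By scaling, they are uniform in $\alpha,\beta$.

1. Indicators of rectangles are uniformly bounded multipliers, and $\|u\|_{\alpha,\beta}^2\asymp\sum_Q\|1_Qu\|_{\alpha,\beta}^2$ over a grid of $\alpha\times\beta$ rectangles.
2. A bounded function with bounded derivatives in the variables $(\xi/\alpha,\eta/\beta)$ is a bounded multiplier. We call it *tame*.
3. In these variables, a bi-Lipschitz change of the first coordinate changes the norm by a bounded factor. So does a bi-Lipschitz change of the second coordinate with bounded higher derivatives.

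For dyadic $\alpha,\beta\le\beta_0$, divide $\mathcal E_0$ into $\alpha\times\beta$ grid rectangles $Q$, with lower left corners $(\xi_Q,\eta_Q)$. Put

$$N_{\alpha,\beta}(F)^2=\sum_Q\big\|1_Q\,e^{-ib\Phi(\xi_Q,\eta)}F\big\|_{\alpha,\beta}^2 .$$

Let $\delta_0\le\beta_0$ be a dyadic length, to be chosen later. Let $\delta$ be the largest dyadic length not exceeding $\min(\delta_0,|b|^{-1/2})$, and set $\|F\|=N_{\delta,\delta}(F)$. These norms are equivalent locally uniformly in $b$, so they define a single Hilbert space $\mathcal H$. We prove estimates for functions and extend them to $\mathcal H$ by density.

We call $b$ *high* if $|b|\ge\delta_0^{-2}$, in which case $|b|\delta^2\asymp1$, and *low* otherwise. The symbol $\|A\|_*$ denotes the operator norm for high $b$, and the essential norm (the distance to the compact operators) for low $b$. Both are submultiplicative. Unless stated otherwise, constants do not depend on $z$ or $\delta_0$.

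If $|b|\alpha\beta\le1$, the function

$$\exp\big(ib[\Phi(\xi_0,\eta)+\Phi(\xi,\eta_0)-\Phi(\xi,\eta)]\big)\tag{3.4}$$

is tame for $\xi-\xi_0=O(\alpha)$, $\eta-\eta_0=O(\beta)$. Indeed, up to a constant and a sign, the bracket is the integral of $\partial_\xi\partial_\eta\Phi$ over $[\xi_0,\xi]\times[\eta_0,\eta]$. The duality of $H^s$ and $H^{-s}$ on each square therefore gives

$$\|F\|\asymp\sup_{\|G\|\le1}|\langle F,G\rangle|.\tag{3.5}$$

Appendix A shows that cutting along any increasing curve is a uniformly bounded operation. Thus, for every set $D$ of the form (2.1),

$$\|1_DF\|\lesssim\|F\|,\tag{3.6}$$

and this holds square by square.

**Observables.** Consider the chord of a line in its cell. At each end that lies on a window, prolong the chord to the highest point of the adjacent cusp excursion. These prolonged chords partition almost every trajectory, and the construction commutes with reversal. An observable $f$ thus becomes a function $\tilde f(\xi,\eta,r)$ on $\mathcal E_0\times\mathbb R$, equal to zero off the prolonged chords.

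Let $f$ be of class $\nu$. For bounded $r$ the region of prolonged chords is cut out by finitely many smooth hypersurfaces, so $\tilde f\in H^s$ there [17]. Large $|r|$ occurs only high in a cusp, whose point at infinity we call $\xi_\infty$. For fixed $(\eta,r)$, the vector moves with $\xi$ along a horocycle at speed $\asymp e^r$, and $\tilde f$ is supported on boundedly many arcs.

For $r\gg1$ the vector is rising. This forces $|\xi-\xi_\infty|\lesssim e^{-r}$, and the Hölder constant on each arc is $O(e^{\nu r})$. For $r\ll-1$ the vector is descending. This forces $|\eta-\xi_\infty|\lesssim e^{r}$, and the Hölder constant is $O(1)$. By scaling,

$$\|\tilde f(\cdot,\cdot,r)\|_{H^s\otimes L^2}\lesssim\begin{cases}e^{-(1/2-s)r},&r\gg1,\\ e^{r/2},&r\ll-1.\end{cases}$$

Put $\varepsilon=(1/2-s)/2$ and $f_z=\int e^{zr}\tilde f\,dr$. This is holomorphic for $-s\le\operatorname{Re}z\le\varepsilon$. The phases in $N_{\delta,\delta}$ act isometrically on $L^2(d\eta)$, so $\|F\|\lesssim\|F\|_{H^s\otimes L^2}$. The Plancherel theorem and the Riemann–Lebesgue lemma give, uniformly in this strip,

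$$\int\|f_z\|^2db\le C_f,\qquad \|f_z\|\to0\quad\text{as }|b|\to\infty.\tag{3.7}$$

## 4. *Contraction of the Evolution Operator*

**Changing the shape of the rectangles.** Let $\alpha\le\delta\le\beta\le\beta_0$ be dyadic with $\alpha\beta=\delta^2$. We estimate the identity map $J$ from the norm $\|\cdot\|$ to the norm $N_{\alpha,\beta}$.

Take a grid rectangle $R$ of size $\delta\times\beta$ and put $u=1_Re^{-ib\Phi(\xi_R,\eta)}F$. By property 1, the sum of $\|u\|_{\delta,\delta}^2$ over all $R$ is comparable to $\|F\|^2$. Since $\partial_\xi\partial_\eta\Phi\asymp1$, we may use the coordinates

$$x=\xi-\xi_R,\qquad y=\partial_\xi\Phi(\xi_R,\eta).$$

On the strip $x\in I_j=[j\alpha,(j+1)\alpha)$, the norm $N_{\alpha,\beta}$ multiplies $u$ by a further phase. By Taylor's formula and $|b|\delta^2\le1$, this phase is $e^{-ibj\alpha y}$ times a tame factor. Let $v_q(x)$ be the Fourier transform of $u$ in $y$. By (3.2), the contribution of $R$ to $N_{\alpha,\beta}(F)^2$ is at most a constant times

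$$\int\sum_j\langle\beta(q-bj\alpha)\rangle^{-2s}\Big(\int_{I_j}|v_q|^2+\alpha^{2s}[v_q]_{I_j}^2\Big)dq.$$

We compare the integrand with $(\delta/\beta)^{2s}\langle\delta q\rangle^{-2s}\|v_q\|_{H^s_\delta}^2$.

We have $|bj\alpha|\le1/\delta$. So for $|q|\ge2/\delta$ the weight is $O\big((\delta/\beta)^{2s}\langle\delta q\rangle^{-2s}\big)$, which suffices. For $|q|<2/\delta$ the seminorm terms add up to at most

$$\alpha^{2s}[v_q]_{\mathbb R}^2\lesssim(\delta/\beta)^{2s}\|v_q\|_{H^s_\delta}^2.$$

There remain the $L^2$ terms with $|q|<2/\delta$. For low $b$ they are bounded by $\int_{|q|<2/\delta}\|v_q\|_2^2\,dq$. This is the square of a compact seminorm, because $u$ has bounded support and $s>0$. For high $b$ we have $\beta|b|\asymp1/\alpha$, so on $I_j$ the weight is $O(\alpha^{2s}|x-q/b|^{-2s})$. Hardy's inequality (3.3) then bounds these terms by $C\alpha^{2s}[v_q]_{\mathbb R}^2$ as well. In both cases

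$$\|J\|_*\lesssim(\delta/\beta)^s.\tag{4.1}$$

**One word.** Let $\gamma=\gamma_w$, and suppose also that $\beta/\alpha\asymp\lambda_w$. Let $Q,Q'$ be $\alpha\times\beta$ grid rectangles such that $\gamma(Q\cap D_w)$ meets $Q'^*$. By (2.3), the map $(\xi,\eta)\mapsto(\gamma\xi,\gamma\eta)$ has Jacobian $\asymp1$ near $Q$. It carries the scales $(\alpha,\beta)$ to $(\beta,\alpha)$ with bounded distortion.

In (3.1) write $F=e^{ib\Phi(\xi_Q,\cdot)}F_0$ on $Q$ and $G=e^{ib\Phi(\xi_{Q'},\cdot)}G_0$ on $Q'$. By (1.2) the factor $\gamma'(\xi)^{-ib}$ cancels. The remaining phase is a constant times (3.4), with $\xi_0=\xi_Q$ and $\eta_0=\gamma^{-1}\xi_{Q'}$. The remaining amplitude is $\lambda_w^{-\operatorname{Re}z}$ times a tame function. Properties 2 and 3 and duality give

$$|\langle L_\gamma1_QF,1_{Q'}G\rangle|\lesssim\lambda_w^{-\operatorname{Re}z}N_{\alpha,\beta}(1_QF)\,N_{\alpha,\beta}(1_{Q'}G).\tag{4.2}$$

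Each $Q$ is paired with boundedly many $Q'$, and conversely. Take $\alpha=2^{-j}\delta$ and $\beta=2^j\delta$, where $4^j\le\lambda_w<4^{j+1}$. Apply (4.2) to $1_{D_w}F$ and $G$, and sum by Cauchy–Schwarz. Then use (4.1) on both factors, together with (3.5) and (3.6). The result is

$$\|L_{\gamma_w}1_{D_w}\|_*\lesssim\lambda_w^{-(s-\sigma)}\qquad\text{if }\ \delta_0\sqrt{\lambda_w}\le\beta_0.\tag{4.3}$$

**Long excursions into a cusp.** The cusp branches form finitely many families

$$\gamma_k(\xi)=\kappa_1^{-1}(\kappa\xi-k),\qquad k\in\mathbb Z.$$

Here $\kappa$ and $\kappa_1$ map the discs of the two cells to the upper half-plane of the cusp. The domains are $E\cap\gamma_k^{-1}E_1^*$, where $E$ and $E_1$ are the sets of lines entering the cusp through the two windows. Both sets have the form (2.1). The coordinate $\kappa\eta$ is bounded on $E$, and $\kappa_1\eta$ is bounded on $E_1$.

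Let $K_1$ be a large fixed power of two. For each power of two $K\ge K_1$ and each sign, put

$$B_K=1_{E_1^*}\sum_kL_{\gamma_k}1_E\,1_{\{K\le\pm\kappa\xi<2K\}}.$$

Only $k=\kappa\xi+O(1)$ contributes, and these branches have $\lambda\asymp K^2$.

If $K\delta\le\beta_0$, take $\alpha=\delta/K$ and $\beta=K\delta$. On a rectangle $Q$ the coordinate $\kappa\xi$ varies by $O(\alpha K^2)=O(1)$. So each $Q$ occurs with boundedly many pairs $(k,Q')$. By reversal, each $Q'$ occurs with boundedly many pairs $(k,Q)$. The proof of (4.3) therefore applies to the whole sum and gives $\|B_K\|_*\lesssim K^{-2(s-\sigma)}$.

If $K\delta>\beta_0$, we need cancellation between different $k$, which is obtained in Appendix B. The two cases together give

$$\|B_K\|_*\lesssim K^{-2(s-\sigma)}\log K.\tag{4.4}$$

For low $b$, Appendix B also gives (4.4) in the operator norm, with a constant depending on $\delta_0$. Since $\sigma<s$ is arbitrary, $\mathcal L_z$ is a holomorphic family of bounded operators on $\mathcal H$ for $-s<\operatorname{Re}z<1$.

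**Iteration.** Write $\mathcal L_z=\mathcal L'+\mathcal L''$, where $\mathcal L''$ is the sum of all the $B_K$ with $K\ge K_0$. By (4.4), $\|\mathcal L''\|_*\to0$ as $K_0\to\infty$, uniformly in $z$ and $\delta_0$. The operator $\mathcal L'$ consists of the remaining $B_K$ and a fixed finite set of branches. For small $\delta_0$, (4.3) and (4.4) give $\|\mathcal L'\|_*\le C_2$, with $C_2$ independent of $K_0$.

The power $(\mathcal L')^n$ is a finite sum $\sum_wL_{\gamma_w}1_{D_w}1_{X_w}(\xi)$, where $X_w$ is a union of at most $n$ arcs. Take $\delta_0$ small in terms of $n$ and $K_0$. Then (4.3) applies to all these words. By (2.4) and compactness, each grid square meets only $O(n)$ of the sets $D_w$ and $O(n)$ of their images.

We factor $(\mathcal L')^n$ through the Hilbert sum $\bigoplus_w\mathcal H$ as the composition of

$$F\mapsto(1_{D_w}1_{X_w}F)_w,\qquad \bigoplus_wL_{\gamma_w}1_{D_w},\qquad (F_w)_w\mapsto\sum_w1_{\gamma_wD_w}F_w.$$

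By (3.6), the first map has norm $O(n^{3/2})$ and the last has norm $O(n^{1/2})$. With (2.2) and (4.3) this gives

$$\|(\mathcal L')^n\|_*\le Cn^2e^{-c(s-\sigma)n},$$

where $C$ is independent of $n$ and $K_0$.

First choose $n$ so that the right side is at most $1/4$. Next choose $K_0$ so that $n(C_2+1)^{n-1}\|\mathcal L''\|_*\le1/4$. Finally choose $\delta_0$. Then

$$\|\mathcal L_z\|_*\le C_2+1,\qquad\|\mathcal L_z^n\|_*\le\tfrac12\qquad(-\sigma\le\operatorname{Re}z\le1).$$

So $1-\mathcal L_z$ is Fredholm throughout the strip, and

$$\|(1-\mathcal L_z)^{-1}\|\le C\qquad\text{for }|b|\ge\delta_0^{-2}.\tag{4.5}$$

By the analytic Fredholm theorem, $(1-\mathcal L_z)^{-1}$ is meromorphic for $-s<\operatorname{Re}z<1$. By (4.5) it has finitely many poles with $-\sigma\le\operatorname{Re}z\le\varepsilon$.

## 5. *Two Point Correlation Functions*

For smooth flows much is known. Representation theory gives the decay rates on quotients of the Lobachevsky plane [3, 4]. Full resonance expansions hold on compact quotients [5], and resonances in the presence of cusps were constructed in [6]. Dolgopyat [7] and Liverani [8] proved exponential mixing in variable negative curvature. Tsujii [9] and Nonnenmacher and Zworski [10] showed that a smooth contact Anosov flow has finitely many resonances up to any decay rate below half the minimal expansion rate.

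For flows with singularities, the results known to us give an unspecified positive exponent. The closest is the theorem of Baladi and Liverani [11] on compact piecewise hyperbolic contact flows, which assumes ergodicity, transversality and subexponential complexity. They point out that discontinuities prevent a direct use of Tsujii's spaces. Sinai billiards are treated in [12] and reviewed in [13], and the hyperbolicity of our polygons is shown in [14].

Our argument obtains Tsujii's bound for a class of discontinuous flows, and it allows cusps. The norm of mixed smoothness and its rescaling come from Baladi and Gouëzel [15], and for low $b$ and finitely many branches the estimate of Section 4 is essentially theirs. The scale $|b|^{-1/2}$ is that of [9], and the passage to a Laplace transform follows [16, 7]. The added ingredients are the estimates (4.1) and (4.4), which are uniform in the frequency.

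**The expansion.** Let $f,g$ be of class $\nu$, and let $\check g$ be $g$ composed with reversal. For $t\in\mathbb R$, let $\mathcal D_t^{(n)}$ be the part of $\mathcal D_t$ coming from vectors that advance by exactly $n$ prolonged chords. By (1.1), for $0<\operatorname{Re}z\le\varepsilon$,

$$\int_{\mathbb R}e^{-zt}\mathcal D_t^{(n)}dt=c_\mu\langle\mathcal L_z^nf_z,\check g_z\rangle .$$

For $t\ge0$ we have $\sum_{n\ge0}\mathcal D_t^{(n)}=\mathcal D_t$ and $\sum_{n\ge0}|\mathcal D_t^{(n)}|\le\|f\|_2\|g\|_2$. For $t<0$ only $n=0$ contributes to this sum, and the bounds on $\tilde f$ in Section 3 show that $e^{-\varepsilon t}\mathcal D_t^{(0)}$ is integrable. The Laplace transform of the sum is therefore holomorphic for $0<\operatorname{Re}z<\varepsilon$. It equals

$$Z(z)=c_\mu\langle(1-\mathcal L_z)^{-1}f_z,\check g_z\rangle,$$

first for high $b$ and then by continuation.

By (3.5) and (4.5), $|Z(z)|\lesssim\|f_z\|\,\|\check g_z\|$ for high $b$. By (3.7), this is integrable on vertical lines and tends to zero at infinity. Increase $\sigma$ slightly, if necessary, so that no pole has real part $-\sigma$. Invert the transform on $\operatorname{Re}z=\varepsilon/2$ and move the contour to $\operatorname{Re}z=-\sigma$. Since $\mathcal D_t$ is continuous, we get for all $t\geq0$

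$$\mathcal D_t(f,g)=\sum_{-\sigma<\operatorname{Re}z_j\le0}A_j(t)e^{z_jt}+O(e^{-\sigma t}).\tag{5.1}$$

The $z_j$ belong to a finite set independent of $f$ and $g$, and the $A_j$ are polynomials of bounded degree.

As $\mathcal D_t$ is bounded, $A_j$ is constant when $\operatorname{Re}z_j=0$. By the mean ergodic theorem, the coefficient of $e^{i\omega t}$ is $\int f\,\Pi_\omega g\,d\mu$, where $\Pi_\omega$ projects onto the eigenfunctions of frequency $\omega$. Our observables are dense in $L^2$, so the flow has finitely many eigenfrequencies.

If $\psi$ has frequency $\omega$, then $1_{\{\psi\ne0\}}(\psi/|\psi|)^k$ has frequency $k\omega$ for every $k$. Hence only $\omega=0$ occurs. By ergodicity, its term in (5.1) is $\int f\,d\mu\int g\,d\mu$.

It remains to remove the dependence of the exponents on $s$ and $\nu$. Let $\mathcal R$ be the set of nonzero poles in $\operatorname{Re}z>-1/2$ of the continuations of $\int_0^\infty e^{-zt}\mathcal D_t\,dt$, for all observables of class $1/2$. The polar parts of $Z$ depend continuously on $\tilde f$ in the norm

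$$\int(e^{-sr}+e^{\varepsilon r})\,\|\tilde f(\cdot,\cdot,r)\|_{H^s\otimes L^2}\,dr,$$

and likewise on $\check g$. Truncating in $r$, mollifying and restricting to the prolonged chords approximates $f$ in this norm by observables of class $1/2$. So only points of $\mathcal R\cup\{0\}$ contribute to (5.1), with orders no greater than for class $1/2$. We have proved the following.

> **Theorem.** Let $\bar{\mathcal F}$ be any surface as in Section 1, for example the double of any hyperbolic polygon of finite area. There are a set $\mathcal R\subset\{-1/2<\operatorname{Re}z<0\}$ and integers $m(z)$, depending only on $\bar{\mathcal F}$, with the following properties. For every $\sigma<1/2$, only finitely many points of $\mathcal R$ have $\operatorname{Re}z\ge-\sigma$. If $0<\sigma<\nu\le1/2$ and $f,g$ are of class $\nu$, then for $t\ge0$
> $$\mathcal D_t(f,g)=\int f\,d\mu\int g\,d\mu+\sum_{z\in\mathcal R,\ \operatorname{Re}z\ge-\sigma}A_z(t)\,e^{zt}+O(e^{-\sigma t}),\tag{5.2}$$
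> where $A_z$ is a polynomial, depending on $f$ and $g$, of degree less than $m(z)$. In particular the flow mixes exponentially.

**Sharpness.** Suppose that on some surface an expansion of this form held for all observables of class $\nu$ with some $\sigma>\nu$. Let its exponents be $z_0=0,z_1,\dots,z_N$, and let the degrees be less than $m$.

Take a smooth $g_0\ne0$ supported over the interior of a cell. Write $Ug=g\circ\phi_\tau$ and put $g=\prod_j(U-e^{\tau z_j})^mg_0$. For small $\tau>0$ this function is smooth and supported over the interior of the cell. Its Fourier transform in $r$ shows that $g\ne0$. The product annihilates all the modes, so $\mathcal D_t(f,g)=O(e^{-\sigma t})$. By the uniform boundedness principle,

$$|\mathcal D_t(f,g)|\le Ce^{-\sigma t}\|f\|_{C^\nu}\tag{5.3}$$

for $f$ supported in a fixed small coordinate ball over the cell.

Let $h=\theta e^{-t}$ with $\theta$ small. Vectors at distance $h$ are at distance $O(he^{t'})$ at time $t'$, unless one of them has passed that close to a vertex. By the flux estimate of Section 1, the exceptional vectors up to time $t$ have measure $O(\theta)$. So the mollification $f_0$ of $\bar g\circ\phi_t$ at scale $h$ differs from $\bar g\circ\phi_t$ by $O(\theta)$ in $L^1$ on the ball.

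For a smooth nonzero cutoff $\chi\ge0$ in the ball, we get

$$\|\chi f_0\|_{C^\nu}\lesssim h^{-\nu},\qquad \mathcal D_t(\chi f_0,g)=\mathcal D_t(\chi,|g|^2)+O(\theta).$$

By mixing, the last expression stays away from zero as $t\to\infty$ if $\theta$ is small and fixed. This contradicts (5.3). Thus *on every surface, no finite expansion of the form (5.2) holds for class $\nu$ with $\sigma>\nu$.*

More smoothness cannot raise the threshold $1/2$ in general. On Artin's surface, a real Maass cusp form with eigenvalue $1/4+\rho^2$ has autocorrelation proportional to the Legendre function $P_{-1/2+i\rho}(\cosh t)$. Its leading terms are nonzero multiples of $e^{(-1/2\pm i\rho)t}$, and infinitely many values of $\rho$ occur.

Finally, let $\sigma_0>0$ be the least value of $|\operatorname{Re}z|$ on $\mathcal R$, with $\sigma_0=1/2$ if $\mathcal R$ is empty. For tiling polygons $\sigma_0$ is determined by the Laplace spectrum [4]. For other polygons our argument does not compute it. The theorem and its sharpness show that the supremum of the decay exponents valid for all observables of class $\nu$ is exactly $\min(\nu,\sigma_0)$. In curvature $-\varkappa^2$ time is rescaled by $\varkappa$, and the characteristic decay time is

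$$\tau_0=\frac{1}{\varkappa\,\min(\nu,\sigma_0)}.$$

## 6. *Appendix A*

We prove (3.6). By scaling, it suffices to treat $u$ supported in $[0,1]^2$, with the norm $\|\cdot\|_{1,1}$, and the multiplier $1_{\{\eta<\iota(\xi)\}}$ with $\iota$ increasing. We regard $u$ as an $H^s$ function of $\xi$ with values in $H^{-s}$, and denote the norm of $H^{-s}$ by $|\cdot|_-$.

For disjoint intervals $J_k$, Hardy's inequality gives

$$\Big[\sum_k1_{J_k}v_k\Big]_{\mathbb R}^2\lesssim\sum_k[v_k]_{\mathbb R}^2+\sum_k\int_{J_k}\frac{|v_k(x)|^2\,dx}{\operatorname{dist}(x,\partial J_k)^{2s}}\lesssim\sum_k[v_k]_{\mathbb R}^2.$$

The corresponding $L^2$ bound is immediate. By duality,

$$\sum_k|1_{J_k}v|_-^2\lesssim|v|_-^2.\tag{6.1}$$

Let $M(\xi)$ be multiplication by $1_{\{\eta<\iota(\xi)\}}$, which is uniformly bounded on $H^{-s}$. By (3.2), we need only estimate the seminorm of $Mu$ on $[0,1]$. We have

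$$M(\xi)u(\xi)-M(\xi')u(\xi')=M(\xi')\big(u(\xi)-u(\xi')\big)+\big(M(\xi)-M(\xi')\big)u(\xi).$$

The first term is controlled by the seminorm of $u$.

For a dyadic interval $I\subset[0,1]$, let $J_I$ be the interval spanned by the values of $\iota$ on $I$ and its neighbours. The second term contributes at most $C\sum_{j\ge0}2^{2sj}a_j(u)^2$ to the squared seminorm, where

$$a_j(u)^2=\sum_{|I|=2^{-j}}\int_I|1_{J_I}u(\xi)|_-^2\,d\xi.$$

By monotonicity, the $J_I$ with a given $j$ form three families with disjoint interiors.

Write $u=\sum_{i\ge0}u_i$, where $u_0+\dots+u_i$ is the average of $u$ over dyadic intervals of length $2^{-i}$. Put $e_i^2=\int|u_i|_-^2d\xi$. For $i\ge1$, Jensen's inequality gives

$$e_i^2\le2^{i-1}\iint_{|\xi-\xi'|\le2^{1-i}}|u(\xi)-u(\xi')|_-^2\,d\xi\,d\xi'.$$

Hence $\sum_i2^{2si}e_i^2\lesssim\|u\|_{1,1}^2$.

We always have $a_j(u_i)\lesssim e_i$. For $i\le j$, apply (6.1) on each interval where $u_i$ is constant to get $a_j(u_i)\lesssim2^{(i-j)/2}e_i$. Thus

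$$2^{sj}a_j(u)\lesssim\sum_{i\le j}2^{-(1/2-s)(j-i)}\,2^{si}e_i+\sum_{i>j}2^{-s(i-j)}\,2^{si}e_i.$$

Both kernels are summable because $0<s<1/2$. Young's inequality gives $\|Mu\|_{1,1}\lesssim\|u\|_{1,1}$, with a constant depending only on $s$.

## 7. *Appendix B*

We prove (4.4) for $K\delta>\beta_0$. The two signs are symmetric, and we take the plus sign. In the coordinates of the cusp put

$$\mathsf f(x,y)=1_{[K,2K)}(x)\,(L_\kappa1_EF)(x,y),\qquad \mathsf g(x,y)=1_{[K/2,4K]}(x)\,(L_{\kappa_1}1_{E_1}G)(-x,-y).$$

Both functions vanish outside a fixed bounded range of $y$.

On the support of $\mathsf f$, the angle $\xi$ is within $O(1/K)=O(\delta)$ of $\xi_\infty=\kappa^{-1}\infty$, and $\kappa'(\xi)\asymp K^2$. Also $\kappa'(\eta)$ is a constant multiple of $e^{-\Phi(\xi_\infty,\eta)}$. So the weight $\kappa'(\eta)^z$ differs from the phase in $N_{\delta,\delta}$ by a tame factor. The same holds for $\mathsf g$. With $\Lambda=\delta K^2$, properties 1–3 and (3.6) give

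$$\|\mathsf f\|_{\Lambda,\delta}\lesssim K\|F\|,\qquad\|\mathsf g\|_{\Lambda,\delta}\lesssim K\|G\|.\tag{7.1}$$

Let $W(u)=\chi(u/K)(u/K)^{-2-2z}$, where $\chi\in C_c^\infty(0,\infty)$ equals $1$ on $[1/2,4]$. The pairing is Möbius invariant, and on the real line its kernel is $4^{1+z}|x-y|^{-2-2z}$. Thus $\langle B_KF,G\rangle=4^{1+z}K^{-2-2z}S$, where

$$\begin{aligned}S&=\sum_k\iint\mathsf f(x,y)\,\mathsf g(k-y,k-x)\,W(x-y)\,dx\,dy\\
&=\frac1{4\pi^2}\sum_{\omega\in2\pi\mathbb Z}\iint\hat{\mathsf f}(p,\omega-p)\,\hat{\mathsf g}(p',\omega-p')\,\hat W(\omega-p-p')\,dp\,dp'.\end{aligned}$$

The second line is Poisson summation.

Put $\rho_\omega(p)=\langle\Lambda p\rangle^s\langle\delta(\omega-p)\rangle^{-s}$. Since $\mathsf f$ has bounded support in $y$, the function $\hat{\mathsf f}(p,\cdot)$ equals its convolution with a fixed Schwartz function. Cauchy–Schwarz then gives

$$\sum_\omega\int\rho_\omega(p)^2|\hat{\mathsf f}(p,\omega-p)|^2dp\lesssim\|\mathsf f\|_{\Lambda,\delta}^2,\tag{7.2}$$

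and likewise for $\mathsf g$.

We have $\langle b\rangle/K\lesssim1/\delta$. Van der Corput's lemma and repeated integration by parts give, for a large constant $C_3$,

$$|W|\lesssim1,\qquad|\hat W|\lesssim K\langle b\rangle^{-1/2},\qquad|\hat W(\zeta)|\lesssim K(K|\zeta|)^{-5}\ \text{ for }|\zeta|\ge C_3/\delta.\tag{7.3}$$

Divide the $p$-axis into $[-1/\Lambda,1/\Lambda]$, then $O(\log K)$ intervals of doubling length reaching $\pm1/\delta$, and then intervals of length $1/\delta$. On each such interval $I$ we have $\langle\Lambda p\rangle/\langle\delta p\rangle\asymp\Lambda|I|\ge1$.

Fix $\omega$ and two intervals $I,I'$, and put $d=\delta\operatorname{dist}(\omega,I+I')$. For $p\in I$ and $p'\in I'$ we have $\langle\delta(\omega-p)\rangle\lesssim\langle d\rangle\langle\delta p'\rangle$, and symmetrically. Hence

$$\rho_\omega(p)\rho_\omega(p')\gtrsim(\Lambda^2|I||I'|)^s\langle d\rangle^{-2s}.\tag{7.4}$$

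Consider the bilinear form with kernel $\hat W(\omega-p-p')$ on $L^2(I)\times L^2(I')$. By the first bound in (7.3), its norm is $O(1)$. For high $b$, the second bound shows that its Hilbert–Schmidt norm is $O(K\delta\sqrt{|I||I'|})$. Since $s<1/2$, its norm is therefore at most

$$C(K^2\delta^2|I||I'|)^s=CK^{-2s}(\Lambda^2|I||I'|)^s.\tag{7.5}$$

We use (7.5) when $d<C_3$. When $d\ge C_3$, the third bound in (7.3) gives the norm $O(K^{-4}d^{-4})$.

By (7.4), in the norms weighted by $\rho_\omega$ each block has norm $O(K^{-2s}\langle d\rangle^{-3})$. For fixed $I$ and an integer $j$, only $O(\log K)$ intervals $I'$ have $j\le d<j+1$. Schur's test, Cauchy–Schwarz in $\omega$ and (7.2) give

$$|S|\lesssim K^{-2s}\log K\;\|\mathsf f\|_{\Lambda,\delta}\|\mathsf g\|_{\Lambda,\delta}.$$

With (7.1) and (3.5), this is (4.4) for high $b$.

For low $b$ the Hilbert–Schmidt bound loses at most a factor $1/\delta_0$. This gives (4.4) in the operator norm with a constant depending on $\delta_0$.

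For the essential norm, note that $K^2\delta^2|I||I'|\ge1$ if $I$ or $I'$ has length $1/\delta$. In that case (7.5) follows from the bound $O(1)$ alone. The loss therefore affects only blocks with $I,I'\subset[-1/\delta,1/\delta]$ and $d<C_3$. There are finitely many such triples $(\omega,I,I')$, and each block is Hilbert–Schmidt. They define a compact operator, so (4.4) holds for the essential norm with a constant independent of $\delta_0$.
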